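\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\newtheorem{tw}{Theorem}[section]
\newtheorem{prop}[tw]{Proposition}
\newtheorem{lem}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\theoremstyle{remark}
\newtheorem{uw}[tw]{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Roots of Dehn twists on symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dehn twists about nonseparating circles have roots on closed surfaces, these roots have odd degree, and they disappear when the surface has boundary. We prove counterparts of all three facts for the Dehn twist $\tau_L$ about a Lagrangian sphere $L$, in every dimension. On closed symplectic manifolds of a given dimension, for spheres that are nonzero in homology mod $2$, the degrees of roots that occur are exactly the odd integers. For example, the twist about the vanishing sphere of the quintic threefold has a cube root. Our main result is that on a Weinstein domain of dimension at least four with $2c_1=0$, no Dehn twist has a nontrivial root. More precisely, a nonzero power $\tau_L^m$ has a root of degree $d$ only if $d$ divides $m$. The proof combines Smith theory in fixed point Floer cohomology with an obstruction in the Fukaya category.
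\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact connected symplectic manifold of dimension $2n$. The \emph{symplectic mapping class group} $\M(X)$ is the group of symplectomorphisms of $X$ that are the identity near $\partial X$, taken up to isotopy through such maps. For $n=1$ it is the ordinary mapping class group of an oriented surface. A parametrized Lagrangian sphere $L\subset X$ determines a \emph{Dehn twist} $\tau_L\in\M(X)$. We use the same letter for a map and for its class. A \emph{root of degree $d$} of $\varphi\in\M(X)$ is a class $h$ with $h^d=\varphi$, and it is \emph{nontrivial} if $d>1$.

On surfaces, roots of twists about nonseparating circles are well understood. Margalit and Schleimer \cite{MS} discovered that they exist on every closed orientable surface of genus at least two. McCullough and Rajeevsarathy \cite{MR} and Monden \cite{Mo} classified them and showed that their degrees are odd, and Parlak and Stukow \cite{PS} did the same for nonorientable surfaces. These classifications rest on Nielsen realization, by which a root comes from a periodic map of the surface cut along the circle. A periodic map that fixes a boundary component pointwise is the identity, so there are no such roots on surfaces with boundary.

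For $n\geq2$ there is no structure theory of this kind, and little is known. Sheridan and Smith \cite{SS} proved that on certain K3 surfaces Dehn twists have no cube roots. Acu and Avdek \cite{AA} constructed roots of some fibered twists along the boundary. Our aim is to show that existence, parity and nonexistence all persist in higher dimensions.

In Section \ref{sec:pre} we fix a model of the Dehn twist. We prove that if $X$ is closed and $L$ is nonzero in homology mod $2$, then every root of $\tau_L$ has odd degree (Proposition \ref{prop:odd}).

In Section \ref{sec:closed} we obtain roots from nodal degenerations with a cyclic symmetry. A smooth projective hypersurface of degree $D$ contains a sphere whose twist has a root of each odd degree dividing $D-2$ (Theorem \ref{tw:hyp}). Hence, in every dimension, parity is the only restriction on the degree (Corollary \ref{wn:degrees}).

In Section \ref{sec:floer} we pass to Liouville domains and develop a substitute for Nielsen realization. We define a notion of positivity for mapping classes, in terms of Floer cohomology in degrees at most zero, and prove that it passes from a class to its $p$-th roots (Proposition \ref{prop:smith}). The tool is the Smith theory of Seidel \cite{SePants} and Shelukhin and Zhao \cite{SZ}. These authors, and earlier Hendricks \cite{He}, used it to compare the ranks of Floer cohomology of a map and of its powers.

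In Section \ref{sec:open} we prove the main result (Theorem \ref{tw:main}): on a Weinstein domain of dimension at least four with $2c_1=0$, a nonzero power $\tau_L^m$ has a root of degree $d$ if and only if $d$ divides $m$. This covers all Milnor fibres and smooth affine hypersurfaces of complex dimension at least two. No assumption is made on the homology class of $L$. In this respect higher dimensions are more rigid than surfaces with boundary, where the chain relation gives roots of separating twists.

\section{Preliminaries}\label{sec:pre}
Identify a neighbourhood of $L$ with a disc bundle in $T^*S^n$, where $S^n$ is the unit sphere, and denote by $r$ the length of a covector. Fix a small $\delta>0$ and an integer $m\geq1$. Let $\beta(r)$ be a smooth nonincreasing function that equals $m\pi$ near $r=0$ and vanishes exactly for $r\geq\delta$. Moving each nonzero covector by the unit speed geodesic flow for time $\beta(r)$ defines a map that extends smoothly over $L$, and by the identity to the rest of $X$. For $m=1$ this map is $\tau_L$, and in general it represents $\tau_L^m$.

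If $X$ is closed, the Picard--Lefschetz formula says that $\tau_L$ acts on $H_n(X;\ff_2)$ by
\[T(x)=x+\langle x,v\rangle v,\qquad v=[L],\]
where $\langle\,,\rangle$ is the intersection form. If $n$ is even, then $L$ has self-intersection number $\pm2$, so its integral class is not divisible by $2$ and $v\neq0$.

The next proof is a coordinate-free form of the matrix computations in \cite{Mo} and \cite[Proposition 2.1]{PS}. It applies equally to a nonseparating two-sided circle in a nonorientable surface.

\begin{prop}\label{prop:odd}
Let $X$ be closed and let $[L]\neq0$ in $H_n(X;\ff_2)$. Then every root of $\tau_L$ has odd degree.
\end{prop}
\begin{proof}
A root of even degree gives an isometry $A$ of $H_n(X;\ff_2)$ with $A^2=T$. Since the form is nondegenerate, the image of $T-1$ is spanned by $v$. As $A$ commutes with $T$, we have $Av=v$. Thus for every $x$,
\[\langle Ax,x\rangle=\langle A^2x,Ax\rangle=\langle x,Ax\rangle+\langle x,v\rangle\langle v,Ax\rangle=\langle x,Ax\rangle+\langle x,v\rangle^2 .\]
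The form is symmetric, so $\langle x,v\rangle=0$ for every $x$. This contradicts $v\neq0$.
\end{proof}

\section{Roots of Dehn twists on closed manifolds}\label{sec:closed}
Let $\Delta\subset\cc$ be a disc centred at $0$ and let $\zeta=e^{2\pi i/d}$. A \emph{symmetric degeneration of degree $d$} consists of a closed complex submanifold $\mathcal X\subset\CP^N\times\Delta$ and a unitary transformation $g$ of $\CP^N$, such that:
\begin{itemize}
\item[(S1)] the projection $\mathcal X\to\Delta$ has exactly one critical point, which is nondegenerate and lies over $0$;
\item[(S2)] $g^d=1$, and the fibres $X_t$ satisfy $g(X_t)=X_{\zeta t}$.
\end{itemize}
Fix $t_0\neq0$ and give $X=X_{t_0}$ the Fubini--Study form. Let $L\subset X$ be the vanishing sphere of the radial path. The following is a higher-dimensional form of the construction of roots from periodic maps in \cite{MR}.

\begin{prop}\label{prop:deg}
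A symmetric degeneration of degree $d$ determines a root $h$ of degree $d$ of $\tau_L$. The specialization map $H^*(X_0)\to H^*(X)$ intertwines $(g^{-1})^*$ with $h^*$.
\end{prop}
\begin{proof}
Let $P_j\colon X_{\zeta^jt_0}\to X_{\zeta^{j+1}t_0}$ be symplectic parallel transport along the circle $|t|=|t_0|$, and put $h=g^{-1}P_0$. Since $g$ preserves the Fubini--Study form, $P_j=g^jP_0g^{-j}$. Therefore
\[P_{d-1}\cdots P_1P_0=g^d(g^{-1}P_0)^d=h^d.\]
The left side is the monodromy, which is symplectically isotopic to $\tau_L$ by the symplectic Picard--Lefschetz theorem \cite{SeLES}. The specialization map is the restriction $H^*(X_0)\cong H^*(\mathcal X)\to H^*(X)$. As a map to $\mathcal X$, $P_0$ is homotopic to the inclusion of $X$, which gives the last assertion.
\end{proof}

If $\tau_L$ has finite order, some of its powers are roots of it. The roots below are never of this kind.

\begin{tw}\label{tw:hyp}
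Let $n\geq1$, let $X\subset\CP^{n+1}$ be a smooth hypersurface of degree $D\geq3$, and let $d>1$ be an odd divisor of $D-2$. Then $X$ contains a Lagrangian sphere $L$, nonzero in $H_n(X;\ff_2)$, such that $\tau_L$ has a root $h$ of degree $d$. Moreover, $e^{2\pi i/d}$ is an eigenvalue of $h$ on $H^*(X;\cc)$, so $h$ is not a power of $\tau_L$.
\end{tw}
\begin{proof}
By Moser's theorem all smooth hypersurfaces of degree $D$ are symplectomorphic, so it suffices to treat one of them. Write the homogeneous coordinates as $(x,y)$, with $x\in\cc$ and $y\in\cc^{n+1}$. Choose forms $q(y)$ and $f(y)$, of degrees $2$ and $D$, whose zero sets $Q$ and $Y$ in $\CP^n$ are smooth and meet transversally. Put
\[X_t=\{x^{D-2}q(y)+f(y)+tx^D=0\}.\]
Consider a singular point of $X_0$. If $x=0$, then $df(y)=0$, which is impossible. If $x\neq0$, then $q(y)=f(y)=0$ and $x^{D-2}dq+df=0$, so $y=0$ by transversality. In the chart $x=1$ the family is $t=-q(y)-f(y)$, which has a nondegenerate critical point at $y=0$. Hence (S1) holds over a small disc.

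Since $d$ is odd, there is a $d$-th root of unity $\eta$ with $\eta^{-2}=\zeta$. The map $g(x,y)=(\eta x,y)$ satisfies (S2), because $\eta^{D-2}=1$. Proposition \ref{prop:deg} now gives $h$.

For even $n$ we have already seen that $L$ is nonzero mod $2$. For odd $n$, the vanishing cycles of nodal degenerations are all conjugate under monodromy, up to sign, and they generate the nonzero free abelian group $H_n(X;\zz)$ \cite{La}. So $L$ is again nonzero mod $2$.

It remains to find the eigenvalues. The group $\langle g\rangle$ fixes the node and $X_0\cap\{x=0\}$, and acts freely on the rest $Z$ of $X_0$. The projection $Z\to\CP^n$ is a covering of degree $D-2$ over $B=\CP^n\setminus(Q\cup Y)$. Its fibres over $Q\cap Y$ are copies of $\cc^*$, and its other fibres are empty. Hence $\chi(Z)=(D-2)\chi(B)$. By the adjunction formula, $\chi(B)$ is the coefficient of $a^n$ in $(1+a)^{n+1}(1+2a)^{-1}(1+Da)^{-1}$, that is
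\[\chi(B)=(-1)^n\sum_{i=0}^n(D-1)^i\neq0.\]
Each nontrivial character of $\langle g\rangle$ has multiplicity $\chi(Z)/d$ in the alternating sum of the groups $H^i(X_0;\cc)$, so it occurs in one of them. Since $X_0$ is homeomorphic to $X/L$, the kernel of $H^*(X_0;\mathbb R)\to H^*(X;\mathbb R)$ has dimension at most one. The odd order map $g$ acts trivially on this kernel. Thus all nontrivial $d$-th roots of unity are eigenvalues of $h^*$. On the other hand, the eigenvalues of $\tau_L^*$ are $\pm1$.
\end{proof}

Taking $D=d+2$ and using Proposition \ref{prop:odd}, we obtain the following.

\begin{wn}\label{wn:degrees}
Let $n\geq1$ and $d>1$. There is a closed symplectic manifold of dimension $2n$ with a Lagrangian sphere $L$, nonzero in homology mod $2$, such that $\tau_L$ has a root of degree $d$, if and only if $d$ is odd. For $n\geq2$ the manifold can be taken simply connected. \qed
\end{wn}

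\section{Floer cohomology of roots}\label{sec:floer}
From now on $X$ is a connected Liouville domain of dimension $2n\geq4$ such that
\begin{equation}\label{eq:hyp}
2c_1(X)=0\qquad\text{and}\qquad H^1(X,\partial X;\zz)=0.
\end{equation}
The second condition holds for every Weinstein domain of dimension at least four. It implies that $\partial X$ is connected, that the symplectomorphisms we consider are exact, and that their isotopies are Hamiltonian. Fix a trivialization of the square of the canonical bundle. Then each of these symplectomorphisms has a unique grading that is trivial near $\partial X$ \cite{SeGr}, and these gradings are compatible with composition and isotopy. We fix a prime $p$ and use coefficients in $\ff_p$.

\subsection*{Fixed point Floer cohomology}
We recall the standard properties that we need; see \cite{SePants,SeII,Ul}. Let $\rho$ be the radial coordinate on the completion of $X$, with $\partial X=\{\rho=1\}$. Composing $\varphi$ with the flow of a Hamiltonian that has small slope $\pm\eps$ in $\rho$ at infinity, one obtains $\zz$-graded groups $HF^*(\varphi,\pm)$, which depend only on the class of $\varphi$ in $\M(X)$.

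We choose signs so that, for the identity and a small Morse function $H$, the Floer complex is the Morse cochain complex of $H$, and the action is the value of $H$. Thus the differential increases action, and
\[HF^*(\mathrm{id},+)=H^*(X),\qquad HF^*(\mathrm{id},-)=H^*(X,\partial X).\]
Conventions in the literature differ by exchanging $\varphi$ and $\varphi^{-1}$. Ours is the one in which a class in $HF^*(\varphi,+)$ gives morphisms from a Lagrangian to its image under $\varphi$; see (F1) below. If $\varphi$ is the identity on a region and its grading there is the shift $[c]$, then the nearby fixed points of a small perturbation have degrees between $-c$ and $2n-c$.

There is an associative pair-of-pants product
\[HF^*(\varphi,+)\otimes HF^*(\psi,+)\to HF^*(\varphi\psi,+),\]
and a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to HF^j(\varphi,-)\to HF^j(\varphi,+)\to H^j(\partial X)\to HF^{j+1}(\varphi,-)\to\cdots.
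\end{equation}
We need the following realization of \eqref{eq:les} by the action filtration. Take a Hamiltonian that has slope $-\eps$ from $\partial X$ until $\rho$ is close to a large number $R$, and then turns to slope $+\eps$. Perturb its minimum by a small Morse function on $\partial X$. The resulting complex $C$ computes $HF^*(\varphi,+)$ and has two kinds of generators.
\begin{itemize}
\item Those in $X$ have action bounded independently of $R$. They span a subcomplex $C^-$, which computes $HF^*(\varphi,-)$.
\item The others have action within $1$ of $-\eps R$. They span the quotient $C^\partial=C/C^-$, a Morse complex of $\partial X$.
\end{itemize}

\subsection*{Smith theory}
Let $C'$ be the Floer complex of the $p$-th power of the perturbed map. It has a $\zz/p$-equivariant version, and so does $C^{\otimes p}$ with the cyclic action. We write $H^*_{eq}$ for equivariant cohomology. It is a module over $\ff_p[u]$, where $u\in H^2(B\zz/p)$, and we write $\widehat H$ for the result of inverting $u$. There is a spectral sequence
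\begin{equation}\label{eq:ss}
H^a(\zz/p;H^b(C'))\Longrightarrow H_{eq}^{a+b}(C'),
\end{equation}
and likewise in each action window.

For any complex $V$, the map $x\mapsto x^{\otimes p}$ induces a natural isomorphism
\begin{equation}\label{eq:frob}
H^*(V)\otimes\widehat H(\ff_p)\cong\widehat H(V^{\otimes p});
\end{equation}
see \cite[Section 3]{SZ}. It takes a class of degree $j$ to a class of degree $pj$. The following is the main theorem of \cite{SZ}, which extends that of \cite{SePants} for $p=2$.

\begin{tw}[Seidel, Shelukhin--Zhao]\label{tw:sz}
There is an equivariant pants product $\mathcal P\colon H_{eq}^*(C^{\otimes p})\to H^*_{eq}(C')$, induced by a map of action-filtered complexes, whose nonequivariant part is the $p$-fold pair-of-pants product. After inverting $u$, it is an isomorphism in every action window with generic, possibly infinite, endpoints.
\end{tw}

In our graded setting, $\mathcal P$ preserves degrees.

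We say that $\varphi\in\M(X)$ is \emph{positive} if
\[HF^j(\varphi,-)=0\ \text{ for all } j\leq0,\qquad\text{and}\qquad HF^0(\varphi,+)\neq0.\]
By \eqref{eq:les}, it then follows that $HF^j(\varphi,+)=0$ for $j<0$, and that $HF^0(\varphi,+)\to H^0(\partial X)=\ff_p$ is an isomorphism.

\begin{prop}\label{prop:smith}
If $\varphi^p$ is positive, then so is $\varphi$. Moreover, if $s\in HF^0(\varphi,+)$ is nonzero, then $s^p\in HF^0(\varphi^p,+)$ is nonzero.
\end{prop}
\begin{proof}
Take $\eps$ so small that $p\eps$ is less than all periods of the Reeb flow. Then $C'$ has a subcomplex $C'^-$ and a quotient $C'^\partial$ as above, which realize \eqref{eq:les} for $\varphi^p$. Choose $M$, independent of $R$, such that all generators of $C^-$ and $C'^-$ have action in $(-M,M)$. For large $R$:
\begin{itemize}
\item the action window $(-pM,\infty)$ selects $(C^-)^{\otimes p}$ and $C'^-$;
\item the action window $(-\infty,p(1-\eps R))$ selects $(C^\partial)^{\otimes p}$ and $C'^\partial$.
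\end{itemize}

Let $x\in H^j(C^-)$ with $j\leq0$. By \eqref{eq:ss} and the positivity of $\varphi^p$, the group $H^{pj}_{eq}(C'^-)$ vanishes. So $\mathcal P(x^{\otimes p})=0$. Theorem \ref{tw:sz} for the first window, together with \eqref{eq:frob}, gives $x=0$. This is the first condition for positivity.

The complexes $C'$ and $C'^\partial$ have no cohomology in negative degrees, and their cohomology in degree zero is $\ff_p$, on which $\zz/p$ can only act trivially. By \eqref{eq:ss},
\begin{equation}\label{eq:deg0}
H^0_{eq}(C')=H^0(C'),\qquad H^0_{eq}(C'^\partial)=H^0(C'^\partial).
\end{equation}
In particular, $H^0_{eq}(C')\to H^0_{eq}(C'^\partial)$ is onto. Theorem \ref{tw:sz} for the whole line and for the second window gives a commutative square
\[\xymatrix{
\widehat H(C^{\otimes p})\ar[r]\ar[d]_{\mathcal P}^{\cong}&\widehat H\big((C^\partial)^{\otimes p}\big)\ar[d]_{\mathcal P}^{\cong}\\
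\widehat H(C')\ar[r]&\widehat H(C'^\partial).}\]
Let $1\in H^0(C^\partial)$ be the unit of $\partial X$. The class $\mathcal P(1^{\otimes p})$ comes from $H^0_{eq}(C'^\partial)$, so it lies in the image of the bottom arrow. Hence $1^{\otimes p}$ lies in the image of the top arrow. By the naturality of \eqref{eq:frob}, the unit lies in the image of $H^0(C)\to H^0(C^\partial)$. Therefore $HF^0(\varphi,+)\neq0$, and $\varphi$ is positive.

Finally, let $s\in H^0(C)$ be nonzero. Then $\mathcal P(s^{\otimes p})\in H^0_{eq}(C')$ is nonzero, since it remains so after inverting $u$. Under \eqref{eq:deg0} this class is $s^p$.
\end{proof}

\section{Roots of Dehn twists on Liouville domains}\label{sec:open}
Fix a Lagrangian sphere $L\subset X$ and write $\tau=\tau_L$. Let $\D(X)$ be the derived Fukaya category of closed exact graded Lagrangian branes over $\ff_p$ \cite{SeBook}. Symplectomorphisms act on it by exact autoequivalences, and isotopic maps give isomorphic functors. Any Lagrangian sphere $E$ defines an object with $\Hom^*(E,E)=H^*(S^n)$. For any two branes, $\Hom^j(E,E')$ is dual to $\Hom^{n-j}(E',E)$. We use two further standard facts.

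\begin{itemize}
\item[(F1)] The closed--open map (\cite{SeICM}, \cite[Section 4.3]{JYZ}) assigns linearly to $a\in HF^0(\varphi,+)$ a natural transformation with components $a_E\colon E\to\varphi E$, for $E\in\D(X)$. It is compatible with isotopies and with products: if $b\in HF^0(\psi,+)$, then
\[(ab)_E=\varphi(b_E)\circ a_E.\]
\item[(F2)] We have $\tau L\cong L[1-n]$ \cite{SeGr}. Counting sections of the Lefschetz fibration with vanishing cycle $L$ defines the \emph{Seidel class} $\sigma\in HF^0(\tau,+)$. Its image under the closed--open map is Seidel's natural transformation \cite[Section 4.3]{JYZ}. For each brane $E$ there is an exact triangle \cite[Section 17]{SeBook}
\begin{equation}\label{eq:tri}
\Hom^*(L,E)\otimes L\longrightarrow E\xrightarrow{\ \sigma_E\ }\tau E\longrightarrow\Hom^*(L,E)\otimes L[1],
\end{equation}
whose first map is evaluation.
\end{itemize}
These constructions involve only signed counts of curves in exact manifolds, so they are available over $\ff_p$.

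The plan is as follows. Proposition \ref{prop:smith} turns a root of $\tau^m$ into a root of the class $\sigma^m$. We construct an object on which $\sigma^m$ is nonzero, while any such root vanishes for degree reasons.

\subsection*{Test objects}
We define objects $K_1,K_2,\ldots$ such that $\Hom^*(L,K_j)$ has dimension two, with generators in degrees
\begin{equation}\label{eq:degK}
0\qquad\text{and}\qquad j(n-1)+1.
\end{equation}
Put $K_1=L$. Given $K_j$, let $K_{j+1}$ be the cone of a nonzero morphism
\[L[j(1-n)-1]\to K_j .\]
This morphism is unique up to a scalar, so $K_{j+1}$ is well defined up to isomorphism. In the long exact sequence for $\Hom^*(L,-)$, the identity of $L$ cancels the second generator in \eqref{eq:degK}, and the top class of $L$ contributes a generator of degree $(j+1)(n-1)+1$. So \eqref{eq:degK} holds for $j+1$.

\begin{lem}\label{lem:K}
Let $h\in\M(X)$ satisfy $hL\cong L[k]$, where $k$ is negative and not divisible by $n-1$. Then $\Hom^0(K_j,hK_j)=0$ for all $j$.
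\end{lem}
\begin{proof}
By induction and the uniqueness of the morphisms above, $hK_j\cong K_j[k]$. So we must show that $\Hom^k(K_j,K_j)=0$. The object $K_j$ is an iterated extension of the objects $L[i(1-n)]$ with $0\leq i<j$. By \eqref{eq:degK}, the group
\[\Hom^k(L[i(1-n)],K_j)=\Hom^{k+i(n-1)}(L,K_j)\]
vanishes unless $k=-i(n-1)$ or $k=(j-i)(n-1)+1$. Both values are excluded.
\end{proof}

\begin{lem}\label{lem:nonzero}
For $m\geq1$, the morphism $(\sigma^m)_{K_{m+1}}$ is nonzero.
\end{lem}
\begin{proof}
We first reduce to a local model. Let $U$ be a cotangent disc neighbourhood of $L$ containing the support of $\tau$ in its interior. After adding an exact form, the Liouville form restricts to the canonical one on $U$. The Lefschetz fibration defining Seidel's natural transformation is trivial outside $U$. Choose inhomogeneous terms supported in $U$, and almost complex structures of contact type along $\partial U$. By the integrated maximum principle \cite[Lemma 7.2]{AS}, the polygons and sections with boundary on $L$ stay in $U$. Hence the subcategory generated by $L$, the action of $\tau$ on it, and the transformation $\sigma$ on it depend only on $U$.

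We may therefore assume that $X$ is the plumbing of $U$ with a second cotangent disc bundle. Then $X$ contains a sphere $L'$ meeting $L$ transversally at one point. Grade $L'$ so that $\Hom^*(L,L')$ is spanned by a morphism $a$ of degree zero. For $j\geq1$, complete $(\sigma^j)_{L'}$ to an exact triangle
\begin{equation}\label{eq:F}
F_j\xrightarrow{\ b_j\ }L'\xrightarrow{\ (\sigma^j)_{L'}\ }\tau^jL'\longrightarrow F_j[1].
\end{equation}
By \eqref{eq:tri}, we can take $F_1=L$ and $b_1=a$. Since $(\sigma^{j+1})_{L'}=\tau^j(\sigma_{L'})\circ(\sigma^j)_{L'}$, the octahedral axiom gives exact triangles
\begin{equation}\label{eq:oct}
F_j\longrightarrow F_{j+1}\xrightarrow{\ c_j\ }\tau^jL\longrightarrow F_j[1]
\end{equation}
such that
\[\tau^j(a)\circ c_j=(\sigma^j)_{L'}\circ b_{j+1}.\]

We claim that $F_j\cong K_j$. Suppose that this holds for $j$. The spaces $\Hom^*(L,L')$ and $\Hom^*(L,\tau^{j+1}L')$ are one-dimensional, so $\dim\Hom^*(L,F_{j+1})\leq2$ by \eqref{eq:F}. If \eqref{eq:oct} split, this dimension would be $4$. Thus $F_{j+1}$ is the cone of a nonzero morphism from $\tau^jL[-1]\cong L[j(1-n)-1]$ to $K_j$, which proves the claim.

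For $0\leq i<m$, the space $\Hom^*(\tau^iL,\tau^mL')$ is concentrated in the positive degree $(m-i)(n-1)$. Hence $\Hom^{-1}(F_m,\tau^mL')=0$. By \eqref{eq:oct}, composition with $c_m$ is injective on $\Hom^0(\tau^mL,\tau^mL')$. Using naturality, we get
\[\tau^m(b_{m+1})\circ(\sigma^m)_{F_{m+1}}=(\sigma^m)_{L'}\circ b_{m+1}=\tau^m(a)\circ c_m\neq0.\qedhere\]
\end{proof}

\subsection*{Powers of a twist}
\begin{lem}\label{lem:pos}
For $m\geq1$, the class $\tau^m$ is positive, and $\sigma^m$ spans $HF^0(\tau^m,+)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:nonzero}, $\sigma^m\neq0$. It remains to prove that $HF^j(\tau^m,-)=0$ for $j\leq0$.

Use the model of Section \ref{sec:pre}, with $\beta$ chosen to equal each positive multiple of $2\pi$ in its range on an interval of positive length. The fixed set consists of the regions $A_i=\{\beta=2\pi i\}$, for $1\leq i\leq m/2$, and the complement $W$ of the open disc bundle $\{r<\delta\}$. On $A_i$ and outside it, our map agrees with a representative of $\tau^{2i}$ that is the identity on the disc bundle enclosed by $A_i$. Hence its grading on $A_i$ is the shift $[2i(1-n)]$. After a small perturbation, all fixed points near $A_i$ have degree at least $2i(n-1)>0$.

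Since $n\geq2$, the manifold $W$ is connected, and the grading is trivial on it. Its boundary components are $\partial X$ and $S=\{r=\delta\}$. Near $S$ our map is the time-one flow of a function $G(r)$ that vanishes on $W$ and is strictly monotone for $r<\delta$. Choose a small Morse function $f$ on $W$, without critical points of index zero, that increases from one boundary component to the other. We take it to be linear in $\rho$ near $\partial X$, and a function of $r$ near $S$ that is monotone in the same direction as $G$. Extend $f$ across $S$ as a monotone function of $r$ that soon becomes constant.

Perturbing by $f$ creates no fixed points near $S$. The fixed points in $W$ are the critical points of $f$, with degrees equal to their indices. We obtain a Floer complex with no generators of degree at most zero. It computes $HF^*(\tau^m,+)$ if $f$ increases towards $\partial X$, and $HF^*(\tau^m,-)$ otherwise. The first case is impossible because $\sigma^m\neq0$.
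\end{proof}

\begin{lem}\label{lem:shift}
If $h\in\M(X)$ commutes with $\tau^m$ for some $m\geq1$, then $hL\cong L[k]$ for some integer $k$.
\end{lem}
\begin{proof}
Put $E=hL$ and $M_j^*=\Hom^*(E,\tau^jE)$. Since $\tau^mE\cong h\tau^mL\cong E[m(1-n)]$, the space $M_m^*$ is concentrated in degrees $m(n-1)$ and $m(n-1)+n$. We first show that $M_1^0=0$.

Let $V=\Hom^*(L,E)$. It is nonzero, since otherwise \eqref{eq:tri} would give $\tau E\cong E$. Let $w$ be the difference between its highest and lowest degrees. Applying $\tau^j$ to \eqref{eq:tri}, we get exact sequences
\[Q_j^{i-1}\to M_j^i\to M_{j+1}^i\to Q_j^i\to M_j^{i+1},\qquad Q_j^*=\Hom^*(E,V\otimes\tau^jL[1]).\]
By duality, the lowest and highest degrees of $Q_j^*$ are $(j+1)(n-1)\mp w$.

Suppose that $w>n$. Then $M_{m-1}^*$ vanishes in degrees above $(m-1)(n-1)+w$. So the top degree part of $Q_{m-1}^*$ lifts to $M_m^*$, in degree $m(n-1)+w$. This is impossible, and hence $w\leq n$. For $j\geq1$ the lowest degree of $Q_j^*$ is now at least $n-2\geq0$, so $M_j^0\to M_{j+1}^0$ is injective. As $M_m^0=0$, it follows that $M_1^0=0$.

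In particular $\sigma_E=0$. By \eqref{eq:tri}, the identity of $E$ factors through a direct sum of shifts of $L$. So some composition $E\to L[k]\to E$ is nonzero. Both objects have endomorphism ring $\ff_p$ in degree zero, and therefore they are isomorphic.
\end{proof}

\subsection*{Nonexistence of roots}
\begin{tw}\label{tw:main}
Let $X$ be a connected Weinstein domain of dimension $2n\geq4$ with $2c_1(X)=0$, or more generally a connected Liouville domain of dimension $2n\geq 4$ satisfying \eqref{eq:hyp}. Let $L\subset X$ be a Lagrangian sphere and let $m\neq0$. Then $\tau_L^m$ has a root of degree $d$ in $\M(X)$ if and only if $d$ divides $m$. In particular, $\tau_L$ has no nontrivial root.
\end{tw}
\begin{proof}
If $d$ divides $m$, then $\tau^{m/d}$ is a root. Suppose that $h^d=\tau^m$ and that $d$ does not divide $m$. After taking inverses, we can assume that $m>0$. Some prime power $p^e$ divides $d$ but not $m$. Replacing $h$ by $h^{d/p^e}$, we can assume that $d=p^e$. We work over $\ff_p$ for this prime.

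The class $h$ commutes with $\tau^m$, so $hL\cong L[k]$ by Lemma \ref{lem:shift}. Then $L[dk]\cong L[m(1-n)]$, and hence
\[k=-\frac md\,(n-1).\]
This integer is negative and is not divisible by $n-1$. By Lemma \ref{lem:K}, the object $K=K_{m+1}$ satisfies $\Hom^0(K,hK)=0$.

By Lemma \ref{lem:pos}, the class $h^{p^e}$ is positive. Applying Proposition \ref{prop:smith} $e$ times, we find $s\in HF^0(h,+)$ such that $s^d\in HF^0(\tau^m,+)$ is nonzero. Again by Lemma \ref{lem:pos}, $s^d$ is a nonzero multiple of $\sigma^m$. Thus $(s^d)_K\neq0$ by Lemma \ref{lem:nonzero}. On the other hand, (F1) gives
\[(s^d)_K=h^{d-1}(s_K)\circ\cdots\circ h(s_K)\circ s_K,\]
and $s_K$ lies in $\Hom^0(K,hK)=0$. This is a contradiction.
\end{proof}

\begin{uw}
The sphere $L$ constructed in Theorem \ref{tw:hyp} lies in the affine part $\{x\neq0\}$ of the hypersurface, and so in a Weinstein subdomain with $c_1=0$. For $n\geq2$, the twist about this one sphere therefore has roots on the closed hypersurface and none on the subdomain. This is what happens on a closed surface when a disc is removed.
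\end{uw}

\begin{uw}
Gradings are used both in Proposition \ref{prop:smith} and in Lemma \ref{lem:K}, and we do not know whether the assumption $2c_1(X)=0$ can be removed from Theorem \ref{tw:main}. We also leave open the determination of the maximal degree of a root on a given closed symplectic manifold.
\end{uw}

\end{document}
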